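\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Wp}{\dot W^{1,p}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Sharp multi-bubble stability for the $L^p$ Sobolev and trace Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of Struwe's decomposition for the Euler--Lagrange equations of the Sobolev inequality on $\R^n$ and of the trace Sobolev inequality on a half space, for every $p\in(1,n)$ and any number of bubbles. The residual of the equation controls the $p$-th power of the gradient distance to a sum of bubbles. When $p\neq2$ and at least two bubbles are present, this exponent is optimal in every dimension.
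\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, $p\in(1,n)$ and $H=\{x\in\R^n:x_1>0\}$, and set
\[
p'=\frac p{p-1},\qquad p^*=\frac{np}{n-p},\qquad p^\sharp=\frac{(n-1)p}{n-p},\qquad \beta=\frac{n-p}{p-1}.
\]
The sharp Sobolev inequality on $\R^n$ \cite{Aub,Tal} and the sharp trace inequality on $H$ \cite{Esc,Naz} are the two classical members of the family studied by Carlen \& Loss \cite{CL} and Maggi \& Neumayer \cite{MN}. We treat them together, letting
\[
(\Omega,\m,q)=(\R^n,\mathcal L^n,p^*)\ \text{ in the \emph{Sobolev case}},\qquad
(\Omega,\m,q)=(H,\mathcal H^{n-1}\llcorner\partial H,p^\sharp)\ \text{ in the \emph{trace case}}.
\]
Let $\Wp$ be the space of $u\in L^{p^*}(\Omega)$ with $\|u\|:=\|\nabla u\|_{L^p(\Omega)}<\infty$, and let
\[
J(u)=\frac1p\int_\Omega|\nabla u|^p\,dx-\frac1q\int|u|^q\,d\m .
\]
For $u\geq0$, the equation $J'(u)=0$ reads $-\Delta_pu=u^{q-1}$ in the Sobolev case. In the trace case it reads $\Delta_pu=0$ in $H$, with $-|\nabla u|^{p-2}\partial_1u=u^{q-1}$ on $\partial H$. For a suitable $c_0>0$ these equations are solved, respectively, by
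\[
U(x)=c_0\big(1+|x|^{p'}\big)^{-(n-p)/p}\qquad\text{and}\qquad U(x)=c_0|x+e_1|^{-\beta}.
\]
A \emph{bubble} is a function $U_{z,s}=s^{-(n-p)/p}U((\cdot-z)/s)$ with $s>0$ and $z\in\operatorname{spt}\m$. The interaction of two bubbles is the symmetric quantity
\[
Q(U_{z,s},U_{z',s'})=\Big(\frac{s^{1/p'}(s')^{1/p}}{s'+|z-z'|}\Big)^\beta,\qquad s\le s'.
\]

Neumayer \cite{Neu} recently proved that minimizing sequences for the inequalities in \cite{CL,MN} cannot split into several profiles. Almost critical sequences do split, and Struwe's theorem \cite{Str} describes how (see section~\ref{ssec:struwe}). This paper concerns the rate of that decomposition. Failure to solve the equation is measured by
\[
\delta(u)=\sup\{\langle J'(u),\varphi\rangle:\|\varphi\|\le1\},
\]
and the distance that one wants to control is
\[
d(u)=\inf\{\|u-\sigma\|:\sigma\text{ is a finite, possibly empty, sum of bubbles}\}.
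\]

For $p=2$ in the Sobolev case, the answer is known. Ciraolo, Figalli \& Maggi \cite{CFM} proved $d\lesssim\delta$ near one bubble. Figalli \& Glaudo \cite{FG} extended this to several bubbles for $n\le5$ and showed that it fails for $n\geq 6$. Deng, Sun \& Wei \cite{DSW} found the sharp rates $\delta|\log\delta|^{1/2}$ for $n=6$ and $\delta^{(n+2)/(2n-4)}$ for $n\ge7$. See \cite{ZZZ} for the trace case. For $p\ne2$, the sharp estimate $d^{\max\{1,p-1\}}\lesssim\delta$ near a single bubble is due to Liu \& Zhang \cite{LZ} (see also Ciraolo \& Gatti \cite{CG}) and, in the trace case, to Yu \& Zhou \cite{YZ}. To our knowledge, no rate was known for $p\neq2$ and two or more bubbles. We determine the sharp one.

\begin{theorem}\label{thm:main}
For each $\nu\ge1$ there are $\eta,C>0$, depending only on $n,p,\nu$, with the following property. Suppose that $u\in\Wp$ and bubbles $\tilde U_1,\dots,\tilde U_\nu$ satisfy $\|u-\sum_i\tilde U_i\|\le\eta$ and $Q(\tilde U_i,\tilde U_j)\le\eta$ for $i\ne j$. Then there are bubbles $U_1,\dots,U_\nu$ such that
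\begin{equation}\label{eq:main}
\Big\|u-\sum_{i=1}^\nu U_i\Big\|^p+\sum_{i<j}Q(U_i,U_j)+|J(u)-\nu J(U)|\le C\,\delta(u).
\end{equation}
\end{theorem}

Together with Struwe's theorem, this gives a global estimate.

\begin{corollary}\label{cor:global}
For each $\Lambda>0$ there is $C=C(n,p,\Lambda)$ such that $d(u)^p\le C\delta(u)$ for all nonnegative $u\in\Wp$ with $\|u\|\le\Lambda$.
\end{corollary}

The results above give better exponents when $p=2$ or $\nu=1$. In all other cases the exponent $p$ cannot be lowered.

\begin{theorem}\label{thm:sharp}
Let $p\ne2$ and $\nu\ge2$. There are $C>0$ and positive functions $u_R\in\Wp$, defined for all large $R$, such that $\|u_R-\sum_{i=1}^\nu U_{iRe_n,1}\|\to0$ as $R\to\infty$ and
\[
\delta(u_R)\le CR^{-\beta},\qquad d(u_R)^p\ge R^{-\beta}/C.
\]
\end{theorem}

Thus the sharp rate $\delta^{1/p}$ does not depend on the dimension, and it does not converge to the rate for $p=2$ as $p\to2$. Our constants come from compactness arguments and are not explicit.

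The proofs for $p=2$ linearize the equation around a sum of bubbles. For $p\ne2$ the sum is too poor an approximation. Between two unit bubbles at distance $R$, an almost solution resembles a $p$-harmonic function with two poles, and this is not a sum of two fundamental solutions. The discrepancy has energy of order $R^{-\beta}$, the same as the interaction one is trying to detect.

We therefore never linearize around a sum. Our main tool is the neck estimate of Theorem~\ref{thm:neck}, which says that the most concentrated bubble is surrounded by an annulus on which $u$ has energy $O(\delta(u))$. To prove it, we follow $u$ outward to the first radius $R$ at which its $p$-superharmonic replacement exceeds the tail of the bubble by a fixed factor. Comparison then lifts $u$ above the bubble by a constant of size $R^{-\beta}$. Testing the equation with the dilation mode shows that such a lift costs $\delta(u)\gtrsim R^{-\beta}$.

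We then cut $u$ along the annulus and argue by induction on $\nu$. A cut creates a residual of size $\delta(u)^{1/p'}$, much larger than $\delta(u)$. For this reason we work throughout with functions that almost solve the equation away from a set carrying little energy.

Several ingredients have antecedents. The relative energy of section~\ref{ssec:rel} and Lemma~\ref{lem:cpt} follow Figalli \& Zhang \cite{FZ}. Nondegeneracy of the bubbles is due to Pistoia \& Vaira \cite{PV} and Ma, Zhang \& Zhou \cite{MZZ}; we reprove it in the classes we need. Playing a positive constant term against a Pohozaev identity is a standard device in Schoen's blow-up analysis, see \cite{LiZhu}. The test function in Lemma~\ref{lem:one} is in the spirit of Boccardo \& Gallou\"et \cite{BG}.

\section{Preliminaries}

Integrals without a specified measure are Lebesgue integrals over $\Omega$, and $B_r=B_r(0)$. We write $\jx=1+|x|$ and $A(\xi)=|\xi|^{p-2}\xi$. Fix a smooth radial $\chi:\R^n\to[0,1]$, supported in $B_2$ and equal to $1$ on $B_1$. Let $\chi_r=\chi(\cdot/r)$ and $\chi_\infty=1$. Constants in $\lesssim$ and $\approx$ depend on $n$, $p$ and the number $M$ of section~\ref{ssec:crit}. In statements about a sequence they may depend on the sequence, but not on its index.

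For a Borel set $S$ let
\[
N(f;S)=\|\nabla f\|^p_{L^p(S\cap\Omega)}+\|f\|^p_{L^{p^*}(S\cap\Omega)}+\|f\|^p_{L^q(S,\m)} .
\]
Then $N(f;\R^n)\approx\|f\|^p$. By H\"older's inequality, $N(\zeta f;S)\lesssim(1+\|\nabla\zeta\|_{L^n}^p)N(f;S)$ for Lipschitz $0\le\zeta\le1$.

\subsection{Bubbles and potentials}\label{ssec:struwe}
Let $\Gamma(x)=c_0|x|^{-\beta}$. We often use the identities $n-p=\beta(p-1)$ and $p(\beta+1)=n+\beta$. We have $U\le\Gamma$ and
\begin{gather}
|\nabla^j(U-\Gamma)|\lesssim|x|^{-\beta-1-j}\qquad(|x|\ge1,\ j\le2),\label{eq:asy}\\
U_{z,s}\approx s^{\beta/p}(s+|x-z|)^{-\beta},\qquad|\nabla U_{z,s}|\lesssim U_{z,s}/(s+|x-z|).\label{eq:bub}
\end{gather}
Also $|\nabla U|\approx\jx^{-\beta-1}$, except that $|\nabla U|\approx|x|^{1/(p-1)}$ on $B_1$ in the Sobolev case. Finally, $U^{q-1}\approx\jx^{-n-p'}$ in the Sobolev case and $U^{q-1}\approx\jx^{-n}$ in the trace case.

For $0\le f\in L^{q'}(\m)$, let $v=\PP[f]\in\Wp$ be the unique solution of
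\[
\int A(\nabla v)\cdot\nabla\varphi=\int f\varphi\,d\m\qquad\text{for all }\varphi\in\Wp .
\]
The map $\PP$ is continuous and order preserving, and $U=\PP[U^{q-1}]$. In the trace case we extend $v$, and the bubbles, evenly to $\R^n$. Then $v$ has a lower semicontinuous $p$-superharmonic representative, which is positive if $f\neq0$. We use the comparison principle and the following standard facts \cite{MZ,KM}.
\begin{itemize}
\item The weak Harnack inequality $(\fint_{B_r}v^{p-1})^{1/(p-1)}\lesssim\inf_{B_r}v$.
\item The functions $\PP[f]$ with $0\le f\le U^{q-1}$ are locally equicontinuous.
\item With $\mu=f\m$, the Wolff potential bound
\begin{equation}\label{eq:wolff}
v(x)\lesssim\int_0^\infty\big(t^{p-n}\mu(B_t(x))\big)^{1/(p-1)}\,\frac{dt}t .
\end{equation}
\end{itemize}

Only Corollary~\ref{cor:global} uses Struwe's theorem, in the following form. \emph{If $u_k\ge0$ is bounded in $\Wp$ and $\delta(u_k)\to0$, then along a subsequence there are $\nu\ge0$ and bubbles $U_{1,k},\dots,U_{\nu,k}$ with $\|u_k-\sum_iU_{i,k}\|\to0$ and $Q(U_{i,k},U_{j,k})\to0$ for $i\ne j$.} This combines global compactness (see \cite{MW,CG} and, in the trace case, \cite{YZ}) with the classification of positive finite energy solutions \cite{Sci,Vet,Zhou}.

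\subsection{The relative energy}\label{ssec:rel}
For vectors or scalars $a,b$, let $F(a,b)=(|a|+|b|)^{p-2}|b|^2$. The following inequalities are elementary; here $\eta>0$ is arbitrary.
\begin{gather}
(A(a+b)-A(a))\cdot b\approx F(a,b),\qquad|A(a+b)-A(a)|\lesssim(|a|+|b|)^{p-2}|b|,\label{eq:F1}\\
|a|\,|A(a+b)-A(a)-DA(a)b|+\big||a+b|^p-|a|^p-pA(a)\cdot b\big|\lesssim F(a,b),\label{eq:F2}\\
(|a|+|b|)^{p-2}|b||c|\le\eta F(a,b)+C_\eta F(a,c),\qquad F(a,b+c)\lesssim F(a,b)+F(a,c),\label{eq:F3}\\
|a|^p+|b|^p\approx|a+b|^p+F(a,b)\approx|a|^p+F(a,b).\label{eq:F4}
\end{gather}
The first inequality in \eqref{eq:F3} also holds with $\eta$ and $C_\eta$ interchanged. Moreover $|b|^p\le\eta|a|^p+C_\eta F(a,b)$ and $F(a,b)\le\eta|a|^p+C_\eta|b|^p$. We also use \eqref{eq:F1} and \eqref{eq:F2} with $q$ in place of $p$. The convex function $g(t)=(1+t)^p-1-pt$, $t\geq0$, satisfies $g\approx tg'\approx tg'-g\approx F(1,t)$.

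\begin{lemma}\label{lem:hardy}
Let $v=\PP[f]>0$ and $\rho\in\Wp$. Set $\psi=\rho/v$ and $\D=\int F(\nabla v,\nabla\rho)$. Then, for $\eta\in(0,1]$ and every Borel set $S$,
\begin{gather}
\int|\nabla v|^pF(1,\psi)+\int fvF(1,\psi)\,d\m\lesssim\D,\label{eq:H1}\\
\|(|\rho|-\eta v)_+\|^p\le C_\eta\D,\qquad N(v;S)+N(\rho;S)\lesssim N(v+\rho;S)+\D.\label{eq:H2}
\end{gather}
\end{lemma}

\begin{proof}
Let $g_l$ be the $C^1$ function that equals $g$ on $[0,l]$ and is affine on $[l,\infty)$. Put $t=|\psi|$ and $t_l=\min\{t,l\}$. Testing the equation for $v$ with $vg_l(t)\in\Wp$ gives
\[
\int fvg_l(t)\,d\m+\int|\nabla v|^p\big(t_lg'(t_l)-g(t_l)\big)=\int g'(t_l)A(\nabla v)\cdot\nabla|\rho| .
\]
By \eqref{eq:F3}, the right side is at most $\eta\int|\nabla v|^pF(1,t_l)+C_\eta\D$. Absorbing the first term and letting $l\to\infty$ proves \eqref{eq:H1}.

By \eqref{eq:F4} and \eqref{eq:H1}, $\int_{\{|\psi|>\eta\}}(|\nabla v|^p+|\nabla\rho|^p)\le C_\eta\D$. This gives the first bound in \eqref{eq:H2}. The second follows from the first, from \eqref{eq:F4}, and from $v\le2|v+\rho|+2(|\rho|-v/2)_+$.
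\end{proof}

Now take $v=U$ and $\psi=\rho/U$, and set
\[
\E(\rho)=\int F(\nabla U,\nabla\rho),\qquad\Pi(\rho)=\int(U+|\rho|)^{q-2}\rho^2\,d\m .
\]
Lemma~\ref{lem:hardy} gives
\begin{gather}
\int\jx^{-p}F(U,\rho)+\int U^qF(1,\psi)\,d\m\lesssim\E(\rho),\label{eq:HU}\\
\Pi(\rho)\lesssim\int U^qF(1,\psi)\,d\m+\E(\rho)^{q/p}.\label{eq:Pi}
\end{gather}
For \eqref{eq:Pi}, note that $|\rho|\le2(|\rho|-U/2)_+$ where $|\psi|>1$. We also have, for $a\in\{0,\beta\}$ and $\eta>0$,
\begin{equation}\label{eq:tr}
\int\jx^aU^qF(1,\psi)\,d\m\le\int\jx^{a-1}\big(\eta F(\nabla U,\nabla\rho)+C_\eta\jx^{-p}F(U,\rho)\big).
\end{equation}
In the Sobolev case this is a pointwise bound. In the trace case, integrate $\partial_1(\jx^{a-n-\beta}g(|\psi|))$ over $H$, and use $\jx|\nabla\psi|\lesssim|\nabla\rho|/|\nabla U|+|\psi|$ together with \eqref{eq:F3}.

Let $\Omega^*=\R^n\setminus\{0\}$ in the Sobolev case and $\Omega^*=\overline H$ in the trace case. Let $m=\min\{p,2\}$.

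\begin{lemma}\label{lem:cpt}
Suppose $0<\eps_k^2=\E(\rho_k)\to0$. Along a subsequence, $\rho_k/\eps_k$ converges a.e. and weakly in $W^{1,m}_{\rm loc}(\Omega^*)$ to a function $\phi$ with $\int\jx^{\beta-n}\phi^2<\infty$. If $\phi=0$, then $\Pi(\rho_k)=o(\eps_k^2)$.
\end{lemma}

\begin{proof}
Since $|b/\eps|^m\lesssim1+\eps^{-2}F(1,b)$ for $\eps\le1$, the first claim follows from \eqref{eq:HU} and Fatou's lemma.

Suppose $\phi=0$. By \eqref{eq:Pi} and \eqref{eq:tr}, it suffices to show that $\eps_k^{-2}\int\jx^{-p-1}F(U,\rho_k)\to0$. The normalized integrand tends to zero a.e., and by \eqref{eq:HU} the complement of $B_K$ contributes $O(1/K)$. It remains to check that $\eps_k^{-2}G_k$, where $G_k=g(|\rho_k|)$, is uniformly integrable on $B_K$.

On $B_K$ we have $F(1,|x|^{1/2}b)\le C_KF(\nabla U,b)$. For $p\le2$ this holds because $\nabla U$ is bounded, and for $p>2$ because $|\nabla U|^{p-2}\ge c_K|x|$. So \eqref{eq:F3} and \eqref{eq:HU} give $\int_{B_K}(G_k+|x|^{1/2}|\nabla G_k|)\le C_K\eps_k^2$. By the $L^1$ Hardy and Sobolev inequalities, $\eps_k^{-2}|x|^{1/2}G_k$ is bounded in $L^{n/(n-1)}(B_K)$. Since $|x|^{-1/2}\in L^n(B_K)$, uniform integrability follows.
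\end{proof}

\subsection{The linearized equation}\label{ssec:lin}
Let $\A=DA(\nabla U)$ and
\[
\langle L\rho,\varphi\rangle=\int\A\nabla\rho\cdot\nabla\varphi-(q-1)\int U^{q-2}\rho\varphi\,d\m .
\]
The dilation mode $W=-\frac p\beta\big(\frac{n-p}pU+x\cdot\nabla U\big)$ solves $LW=0$. It satisfies $|W|\lesssim U$ and $|\nabla W|\lesssim|\nabla U|$, and \eqref{eq:asy} holds for $W$ as well. Let $\mathcal K$ be the span of $W$ and of the derivatives of $U$ in the directions tangent to $\operatorname{spt}\m$.

Fix a basis $\{Z_a\}$ of $\mathcal K$ and functions $\xi_a\in C^\infty_c(\Omega\cap B_2\setminus\overline B_1)$ with $\int\xi_aZ_b=\delta_{ab}$. We call $\rho$ \emph{normalized} if $\int\rho\,\xi_a=0$ for all $a$. If $u_k\rightharpoonup U$, the inverse function theorem provides $(z_k,s_k)\to(0,1)$ for which $s_k^{(n-p)/p}u_k(z_k+s_k\,\cdot)-U$ is normalized.

For $\alpha\in(0,\beta)$, let $b_\alpha=|x|^{-\alpha}(1-\eta x_1/|x|)$ with $\eta=\eta(\alpha)>0$ small. By \eqref{eq:asy}, $\A$ is asymptotic to a multiple of $|x|^{\beta+2-n}(I+(p-2)x\otimes x/|x|^2)$. For this matrix in place of $\A$, the function $-\dv(\A\nabla|x|^{-\alpha})$ is a positive multiple of $\alpha(\beta-\alpha)|x|^{\beta-\alpha-n}$. Hence, for large $|x|$,
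\begin{equation}\label{eq:bar}
-\dv(\A\nabla b_\alpha)\ge c|x|^{\beta-\alpha-n}\ \text{ in }\Omega,\qquad-\A\nabla b_\alpha\cdot e_1\ge c|x|^{\beta-\alpha-n+1}\ \text{ on }\partial\Omega .
\end{equation}

\begin{lemma}\label{lem:liou}
Let $\phi\in W^{1,m}_{\rm loc}(\Omega^*)$ satisfy $\langle L\phi,\varphi\rangle=0$ for all $\varphi\in C_c^\infty(\Omega^*)$. If $\phi\in L^{p^*}$ or $\int\jx^{\beta-n}\phi^2<\infty$, then $\phi\in\mathcal K$.
\end{lemma}

\begin{proof}
Under either assumption, $\phi\in L^{n/(n-1)}(B_1)$ and $\int\jx^{\kappa-n}|\phi|<\infty$ for some $\kappa\in(0,\beta/2)$.

\emph{Sobolev case.} The coefficient $y(r)$ of $\phi$ along a spherical harmonic of degree $\ell$ solves $(ay')'=(\lambda_\ell b-c)y$, where
\[
a=(p-1)|U'|^{p-2}r^{n-1},\quad b=|U'|^{p-2}r^{n-3},\quad c=(q-1)U^{q-2}r^{n-1},\quad\lambda_\ell=\ell(\ell+n-2).
\]
If $\ell=0$, then $aW^2(y/W)'$ is constant for large $r$, and $aW^2\approx r^{1-\beta}$. A nonzero constant would keep $|y|$ bounded away from zero at infinity. So $y$ is a multiple of $W$.

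If $\ell\ge1$, let $z=-U'>0$, which solves the equation with $\ell=1$. Put $w=y/z$ and $h=az^2w'$, so that $h'=(\lambda_\ell-\lambda_1)bz^2w$. Note that $az^2\approx r^{n-1+p'}$ near zero and $az^2\approx r^{-\beta-1}$ near infinity. Suppose $h(r_0)\ne0$; we may assume $w(r_0)\ge0$. If $h(r_0)>0$, then $h\ge h(r_0)$ on $(r_0,\infty)$, and so $y\gtrsim r$ at infinity. If $h(r_0)<0$, then $h\le h(r_0)$ on $(0,r_0)$, and so $y\gtrsim r^{1-n}$ at zero. Both are excluded. Thus $h\equiv0$, so $w$ is constant, and $w=0$ when $\ell\ge2$.

\emph{Trace case.} By elliptic estimates on dyadic annuli, $\phi$ is smooth on $\overline H$ and $\phi=o(|x|^{-\kappa})$. Since $U^{q-2}\approx\jx^{\beta-n}$, \eqref{eq:bar} shows that each $b_\alpha$ is a strict supersolution of $L$ for large $|x|$. The maximum principle gives $|\phi|\le Cb_{3\beta/4}+\eta b_\kappa$ there, for every $\eta>0$. Hence $|\nabla^j\phi|\lesssim\jx^{-3\beta/4-j}$ for $j\le2$.

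We now linearize the integral identity used to classify solutions in \cite{SZ,Zhou}. For $V$ a multiple of $u^{-p/(n-p)}$, the equation $J'(u)=0$ becomes
\[
\Delta_pV=\frac n{p'}\frac{|\nabla V|^p}V\ \text{ in }H,\qquad A(\nabla V)\cdot e_1=\text{const}\ \text{ on }\partial H .
\]
The bubble corresponds to $V=|x+e_1|^{p'}/p'$, for which $A(\nabla V)=x+e_1$. Let $f=V\phi/U$ and $X=DA(\nabla V)\nabla f=(D^2V)^{-1}\nabla f$. The linearized problem is
\begin{equation}\label{eq:X}
V\dv X=n(\nabla V\cdot X-f)\ \text{ in }H,\qquad X_1=0\ \text{ on }\partial H .
\end{equation}
Put $T_{ij}=\partial_jX_i-\frac1n(\dv X)\delta_{ij}$. Differentiating \eqref{eq:X} gives $V\partial_j\dv X=n\,\partial_iV\,T_{ij}$. Therefore $\partial_i(V^{1-n}T_{ij})=0$, and
\[
\partial_i(V^{1-n}T_{ij}X_j)=V^{1-n}\operatorname{tr}(T^2).
\]
The flux through $\partial H$ vanishes because $X_1=0$ there. Since $|X|+\jx|T|\lesssim\jx^{1+\beta/4}$, the flux through $\partial B_r$ is $O(r^{-\beta/2})$. So $\int V^{1-n}\operatorname{tr}(T^2)=0$.

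Differentiating $D^2V\,X=\nabla f$ shows that $D^2V\,T$ is symmetric. Thus $T$ is diagonalizable with real eigenvalues, and so $T=0$. It follows that $\dv X$ is constant and $X=ax+b$ with $b_1=0$. Since $X$ determines $f$ through \eqref{eq:X}, the space of solutions has dimension at most $n=\dim\mathcal K$.
\end{proof}

\subsection{Almost critical functions}\label{ssec:crit}
Let $\gamma\in(0,1]$ and $M\ge1$. We say that $u\in\Wp$ is \emph{$(\gamma,M)$-critical} if $u\ge0$, $\|u\|\le M$, and there is a Lipschitz function $\zeta:\R^n\to[0,1]$ with $\|\nabla\zeta\|_{L^n}\le M$ such that
\begin{equation}\label{eq:crit}
|\langle J'(u),\zeta\varphi\rangle|\le\gamma\|\varphi\|\ \text{ for all }\varphi\in\Wp,\qquad N(u;E)\le\gamma,\quad\text{where }E=\{\zeta<1\}.
\end{equation}
This notion is invariant under the translations and dilations that preserve $J$. A nonnegative $u$ with $\|u\|\le M$ and $\delta(u)\le\gamma$ is $(\gamma,M)$-critical, with $\zeta=1$. Writing $\varphi=\zeta\varphi+(1-\zeta)\varphi$, we obtain from \eqref{eq:crit} that
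\begin{equation}\label{eq:res}
|\langle J'(u),\varphi\rangle|\lesssim\gamma\|\varphi\|+\gamma^{1/p'}N(\varphi;E)^{1/p}\lesssim\gamma^{1/p'}\|\varphi\| .
\end{equation}

\section{Estimates near a single bubble}

In this section $u$ is $(\gamma,M)$-critical, $\rho=u-U$ is normalized, and $\psi=\rho/U$. For $r\in[2,\infty]$ let
\[
\E_r=\E(\chi_{2r}\rho),\qquad e_r=\int_{B_{4r}\setminus B_r}\big(F(\nabla U,\nabla\rho)+|x|^{-p}F(U,\rho)\big),
\]
with $e_\infty=0$. Applying \eqref{eq:H2} to $U$ and $\chi_{2r}\rho$ gives
\begin{equation}\label{eq:holes}
N(U;E\cap B_{2r})+N(\rho;E\cap B_{2r})\lesssim\gamma+\E_r .
\end{equation}
Suppose that $\E_r\le1$, and let $\varphi$ be a Lipschitz function supported in $\overline B_{2r}$ with $|\varphi|\le U$ and $|\nabla\varphi|\le|\nabla U|$. By \eqref{eq:res} and \eqref{eq:holes}, $|\langle J'(u),\varphi\rangle|\lesssim\gamma+\E_r$. Since $J'(U)=0$, it follows from \eqref{eq:F2}, \eqref{eq:HU} and \eqref{eq:Pi} that
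\begin{equation}\label{eq:lin}
|\langle L\rho,\varphi\rangle|\lesssim\gamma+\E_r .
\end{equation}

\begin{lemma}\label{lem:loc}
There is $\eta_0=\eta_0(n,p,M)>0$ such that if $\gamma,\,1/r,\,\E_r\le\eta_0$, then $\E_r\lesssim\gamma+e_r$.
\end{lemma}

\begin{proof}
Test $J'(u)=J'(u)-J'(U)$ with $\chi_r\rho$. We have $|\nabla U|\approx U/|x|$ for $|x|\ge1$. So by \eqref{eq:F1} and \eqref{eq:F3}, the gradient term is at least $c\E_r-Ce_r$. The term involving $\m$ is $O(\Pi(\chi_{2r}\rho))$. By \eqref{eq:res} and \eqref{eq:holes},
\[
|\langle J'(u),\chi_r\rho\rangle|\lesssim\gamma+\gamma^{1/p'}(\gamma+\E_r)^{1/p}.
\]
Young's inequality now gives
\begin{equation}\label{eq:cacc}
\E_r\lesssim\gamma+e_r+\Pi(\chi_{2r}\rho).
\end{equation}

If the lemma fails, there is a sequence along which $r\to\infty$, $\E_r\to0$ and $\gamma+e_r=o(\E_r)$. Let $\phi$ be the limit of $\chi_{2r}\rho/\E_r^{1/2}$ given by Lemma~\ref{lem:cpt}. It is normalized, and by \eqref{eq:lin} it solves $L\phi=0$ in $\Omega^*$. So $\phi=0$ by Lemma~\ref{lem:liou}. Then $\Pi(\chi_{2r}\rho)=o(\E_r)$, which contradicts \eqref{eq:cacc}.
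\end{proof}

For $p<2$, the relative energy controls only $\|\rho\|^2$. The next lemma recovers the power $p$.

\begin{lemma}\label{lem:one}
There is $\eta_1=\eta_1(n,p,M)>0$ such that if $\gamma,\|\rho\|\le\eta_1$, then $\|\rho\|^p+|J(u)-J(U)|\lesssim\gamma$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:loc} with $r=\infty$ gives $\E(\rho)\lesssim\gamma$. Hence $\Pi(\rho)\lesssim\gamma$, and $|J(u)-J(U)|\lesssim\gamma$ by \eqref{eq:F2}. If $p\ge2$, then $\|\rho\|^p\le\E(\rho)$ and we are done.

Assume $p<2$. Let $S=\{\zeta=1\}\cap\{|\psi|<1/2\}$. By \eqref{eq:holes}, \eqref{eq:H1} and \eqref{eq:F4},
\begin{equation}\label{eq:bad}
N(U;E)+N(\rho;E)+\int_{\Omega\setminus S}\big(|\nabla\rho|^p+|\psi|^p|\nabla U|^p\big)\lesssim\gamma .
\end{equation}
Put $\eps=\gamma^{1/p}\le1/2$ and $Y=\int U^q|\psi|^p\,d\m$. Let $\Theta$ be the odd function with $\Theta'(t)=(\eps+|t|)^{p-2}1_{\{|t|<1/2\}}$. Then $|\Theta(t)|\lesssim\min\{|t|,1\}^{p-1}$. Below, $\Theta$ and $\Theta'$ are evaluated at $\psi$.

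\emph{Step 1:} We show that
\begin{equation}\label{eq:T}
I:=\int\zeta\,\Theta'F(\nabla U,U\nabla\psi)\lesssim\gamma+\eps^{p-1}\|\rho\|+Y .
\end{equation}
We have $U\nabla\psi=\nabla\rho-\psi\nabla U$, and $\|\psi\nabla U\|_{L^p}\lesssim\|\rho\|$ by Hardy's inequality. Hence $\|U\Theta\|\lesssim1+\eps^{p-2}\|\rho\|$. Since $\gamma\eps^{p-2}\le\eps^{p-1}$, \eqref{eq:crit} gives
\[
|\langle J'(u)-J'(U),\zeta U\Theta\rangle|\lesssim\gamma+\eps^{p-1}\|\rho\| .
\]
On the left, the term containing $\nabla\zeta$ is $O(\gamma)$ by \eqref{eq:bad}. The term involving $\m$ is $O(Y+\Pi(\rho))$, as one sees by separating $|\psi|\le1/2$ from $|\psi|>1/2$. So, with $\mathbf a=A(\nabla u)-A(\nabla U)$,
\begin{equation}\label{eq:T1}
\int\zeta\,\mathbf a\cdot\big(\Theta\nabla U+\Theta'U\nabla\psi\big)\lesssim\gamma+\eps^{p-1}\|\rho\|+Y .
\end{equation}

By \eqref{eq:F2}, $\mathbf a\cdot\nabla U=(p-1)A(\nabla U)\cdot\nabla\rho+O(F(\nabla U,\nabla\rho))$. Where $|\psi|<1/2$, write $\nabla u=(1+\psi)\nabla U+U\nabla\psi$ and use \eqref{eq:F1} to get
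\[
\mathbf a\cdot U\nabla\psi\ge cF(\nabla U,U\nabla\psi)+\big((p-1)\psi+O(\psi^2)\big)A(\nabla U)\cdot U\nabla\psi .
\]
Since $\Theta'\psi^2\le|\psi|$, \eqref{eq:F3} bounds $\Theta'\psi^2|\nabla U|^{p-1}U|\nabla\psi|$ by a multiple of
\[
G:=F(\nabla U,\nabla\rho)+|\nabla U|^pF(1,\psi),
\]
and $\int G\lesssim\gamma$. As $\nabla(\rho\Theta)=\Theta\nabla\rho+\psi\Theta'U\nabla\psi$, we arrive at
\[
\mathbf a\cdot\big(\Theta\nabla U+\Theta'U\nabla\psi\big)\ge c\,\Theta'F(\nabla U,U\nabla\psi)+(p-1)A(\nabla U)\cdot\nabla(\rho\Theta)-CG .
\]
Finally, $\rho\Theta\ge0$, so the equation for $U$ and \eqref{eq:bad} give
\[
\int\zeta A(\nabla U)\cdot\nabla(\rho\Theta)=\int\zeta U^{q-1}\rho\Theta\,d\m-\int\rho\Theta A(\nabla U)\cdot\nabla\zeta\ge-C\gamma .
\]
Thus \eqref{eq:T} follows from \eqref{eq:T1}.

\emph{Step 2:} Let $I_1=\int U^p|\nabla\psi|^p$ and $I_2=\int|\psi|^p|\nabla U|^p$, which are finite. For $t\in(0,1]$ and $\eta>0$ we have
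\[
|b|^p\le\eta t^p|a|^p+C_\eta t^{p-2}F(a,b).
\]
Indeed, if the first term does not suffice, then $|a|+|b|\le C_\eta|b|/t$. Use this on $S$ with $t=\eps+|\psi|$, $a=\nabla U$, $b=U\nabla\psi$, and use \eqref{eq:bad} off $S$. We find
\[
I_1\le C\eta I_2+C_\eta(I+\gamma).
\]
Testing the equation for $U$ with $U\min\{|\psi|,l\}^p$ and letting $l\to\infty$ gives $I_2\le Y+pI_2^{1/p'}I_1^{1/p}$. So $I_2\lesssim Y+I_1$. Taking $\eta$ small, we obtain $\|\rho\|^p\lesssim I_1+I_2\lesssim I+\gamma+Y$. By \eqref{eq:T} and Young's inequality,
\begin{equation}\label{eq:Y}
\|\rho\|^p\lesssim\gamma+\int U^{q-p}|\rho|^p\,d\m .
\end{equation}

\emph{Step 3:} If the lemma fails, there is a sequence with $\|\rho\|\to0$ and $\gamma=o(\|\rho\|^p)$. Along a subsequence, $\rho/\|\rho\|\rightharpoonup\phi$ in $\Wp$. The integral in \eqref{eq:Y} is sequentially weakly continuous on $\Wp$, because $U^{q-p}\in L^{q/(q-p)}(\m)$ and $p<q$. Hence $\phi\ne0$. But $\phi$ is normalized, and \eqref{eq:lin} together with $\E(\rho)\lesssim\gamma=o(\|\rho\|)$ gives $L\phi=0$ in $\Omega^*$. This contradicts Lemma~\ref{lem:liou}.
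\end{proof}

\section{The neck estimate}

We now prove our main tool. The hypothesis $s_j\ge1/2$ below says that $U$ is, up to a factor of two, the most concentrated bubble. To lighten notation, we drop the index $k$ from all terms of a sequence; limits are taken as $k\to\infty$.

\begin{theorem}\label{thm:neck}
Let $\nu\ge2$. Consider a sequence of $(\gamma,M)$-critical functions $u$, with $M$ fixed, $\gamma\to0$ and $u-U$ normalized. Suppose that $\|u-U-\sum_{j=2}^\nu U_j\|\to0$, where $U_j=U_{z_j,s_j}$, $s_j\ge1/2$ and
\[
\bar R:=\frac1{32}\min_{j\ge2}\frac{s_j+|z_j|}{s_j^{1/p}}\to\infty .
\]
Then along a subsequence there are radii $R\to\infty$ with $R\le\bar R$ such that
\begin{equation}\label{eq:neck}
R^{-\beta}+N(u;B_{4R}\setminus B_{R/2})\lesssim\gamma .
\end{equation}
\end{theorem}

Observe that $\bar R^{-\beta}\approx\max_jQ(U,U_j)$. Since $16\bar R\le s_j+|z_j|$, \eqref{eq:bub} gives $U_j+\bar R|\nabla U_j|\lesssim\bar R^{-\beta}$ on $B_{8\bar R}$. Consequently
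\begin{equation}\label{eq:others}
N(U_j;B_{8\bar R})\lesssim\bar R^{-\beta}\to0\qquad(j\ge2).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:neck}]
We pass to subsequences freely.

\emph{Step 1:} We replace $u$ by the $p$-superharmonic function $v=\PP[u^{q-1}]$. Let $\D=\int F(\nabla v,\nabla(u-v))$. By \eqref{eq:F1}, \eqref{eq:res} and \eqref{eq:H2},
\[
\D\approx\langle J'(u),u-v\rangle\lesssim\gamma+\gamma^{1/p'}(\gamma+\D)^{1/p},
\]
so $\D\lesssim\gamma$. Hence $\|u-v\|\to0$, and $v\to U$ in $L^{p^*}_{\rm loc}$. Also, by \eqref{eq:H2},
\begin{equation}\label{eq:uv}
|u-v|\le\eta v+\omega_\eta,\qquad\omega_\eta\geq0,\quad\|\omega_\eta\|^p_{L^{p^*}}\le C_\eta\gamma\qquad(0<\eta\le1).
\end{equation}

Next we claim that, uniformly on $\R^n$,
\begin{equation}\label{eq:low}
v\ge(1-o(1))\max\{U,U_2,\dots,U_\nu\}.
\end{equation}
Bubbles are positive, so $\min\{u,U\}\to U$ in $L^q(\m)$. The functions $\PP[\min\{u,U\}^{q-1}]\le v$ therefore converge to $U$ in $\Wp$, and by equicontinuity they converge locally uniformly. For fixed $K$, comparison outside $B_K$ gives $v\ge(\min_{\partial B_K}v)(K/|x|)^\beta$ there. Since $U\le\Gamma$ and $U/\Gamma\to1$ at infinity, we get $v\ge(1-o(1))U$. After rescaling, the same argument applies to each $U_j$.

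\emph{Step 2:} We find a constant $\eta_*\in(0,1]$ and radii $r=R^*\approx\bar R$ such that
\begin{equation}\label{eq:lift}
v\ge(1+\eta_*)\Gamma(r)\quad\text{on }\overline B_r .
\end{equation}
Here $\Gamma(r)=c_0r^{-\beta}$. Let $j$ attain the minimum in the definition of $\bar R$.

Suppose first that $s_j\to\infty$. Then $(s_j+|z_j|)/\bar R\to\infty$, and $U_j\ge c\bar R^{-\beta}$ on $B_{s_j+|z_j|}$. By \eqref{eq:low}, \eqref{eq:lift} holds with $\eta_*=1$ and $R^*=K\bar R$ for a large constant $K$.

Suppose instead that $s_j$ is bounded. Take $R^*=|z_j|\approx\bar R$ and let $V(y)=(R^*)^\beta v(R^*y)$. By \eqref{eq:low}, $V\ge(1-o(1))\Gamma$ on $\{|y|\ge1/2\}$. By \eqref{eq:low} and \eqref{eq:bub}, there is a fixed $\varrho\le1/8$ such that $V\ge\Gamma+1$ on $\overline B_\varrho(z_j/R^*)$.

We propagate this inequality with Hopf's barrier. Assume that $|z|=1$ and $V\ge\Gamma+\eta$ on $\overline B_\varrho(z)$. Let $b=|y-z|^{-\alpha}-(3\varrho)^{-\alpha}$. For $\alpha$ large, $\dv(DA(\nabla\Gamma)\nabla b)>0$ on the annulus $\{\varrho\le|y-z|\le3\varrho\}$. So for a small fixed $\tau>0$, independent of $z$, we have $\Delta_p(\Gamma+\tau b)>0$ and $\tau b\le\eta$ on this annulus. By comparison, $V\ge(1-o(1))(\Gamma+\tau b)$ there. Hence $V\ge\Gamma+\eta'$ on $\overline B_{2\varrho}(z)$ for a fixed $\eta'>0$.

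After a bounded number of such steps, $V\ge(1+\eta_*)c_0$ on the whole unit sphere. The minimum principle gives \eqref{eq:lift}.

\emph{Step 3:} We choose $R$ and estimate the energy on the annulus. Let $R^+$ be the smallest $r\ge1$ of the form $2^{-i}R^*$, $i\ge0$, for which \eqref{eq:lift} holds. Then $R^+\to\infty$, because $v\to U\le\Gamma$ in $L^{p^*}_{\rm loc}$. Let $R=2^{-i_0}R^+$, with $i_0\ge1$ fixed so that $R\le\bar R$. By minimality, $\min_{\overline B_R}v\le2\Gamma(R)$. The weak Harnack inequality on $B_{8R}$ and \eqref{eq:uv} now give
\begin{equation}\label{eq:mean}
\Big(\fint_{B_{8R}\cap\Omega}u^{p-1}\Big)^{1/(p-1)}\lesssim R^{-\beta}+R^{1-n/p}\gamma^{1/p}.
\end{equation}

Let $\theta$ be a standard cutoff supported in $\mathcal A=B_{8R}\setminus B_{R/4}$ and equal to $1$ on $B_{4R}\setminus B_{R/2}$. Define $\kappa\in(0,1)$ by $\frac1p=\frac\kappa{p^*}+\frac{1-\kappa}{p-1}$, and let $l=1/(1-\kappa)$. By \eqref{eq:others}, $\|u\|_{L^q(\mathcal A,\m)}\to0$. So when we test \eqref{eq:res} with $\theta^{lp}u$, the term involving $\m$ can be absorbed. Together with H\"older's inequality, this gives
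\[
\|\theta^lu\|\lesssim R^{-1}\|\theta^{l-1}u\|_{L^p(\mathcal A)}+\gamma^{1/p}\lesssim R^{-1}\|\theta^lu\|^\kappa\,\|u\|_{L^{p-1}(\mathcal A)}^{1-\kappa}+\gamma^{1/p}.
\]
By Young's inequality and \eqref{eq:mean},
\begin{equation}\label{eq:ann}
N(u;B_{4R}\setminus B_{R/2})\lesssim\|\theta^lu\|^p\lesssim R^{-\beta}+\gamma .
\end{equation}
It remains to show that $R^{-\beta}\lesssim\gamma$ along a subsequence. Assume instead that
\begin{equation}\label{eq:contra}
\gamma=o(R^{-\beta}).
\end{equation}

\emph{Step 4:} We find a smaller radius inside which the relative energy is a small multiple of $R^{-\beta}$. Let $\rho=u-U$ and use the notation of section~3. By \eqref{eq:others}, $\|\chi_{2R}\rho\|\to0$, so $\E_R\to0$. By \eqref{eq:ann} and \eqref{eq:contra}, $e_R\lesssim R^{-\beta}$. Thus $\E_R\lesssim R^{-\beta}$ by Lemma~\ref{lem:loc}.

Fix a large integer $\ell$. From now on, $C$ and $c$ do not depend on $\ell$. By \eqref{eq:HU}, the radii $r_i=4^{-i}R$ satisfy $\E_{r_i}\le C\E_R$ for $1\le i\le\ell$, and $\sum_{i=1}^\ell e_{r_i}\le C\E_R$. So for some $r=r_i$, Lemma~\ref{lem:loc} gives
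\begin{equation}\label{eq:small}
\E_r\le C(\gamma+e_r)\le(C/\ell+o(1))R^{-\beta}.
\end{equation}

\emph{Step 5:} We test with a truncation of the dilation mode. Fix $K_0$ such that $\Gamma/2\le W\le2\Gamma$ and $|\nabla W|\approx|\nabla\Gamma|$ outside $B_{K_0}$. Fix a smooth convex $\Psi:\R\to\R$ with $\Psi(t)=0$ for $t\le1$ and $\Psi(t)=t-3/2$ for $t\ge2$. With $\tau=\Gamma(r)$, define
\[
(\varphi,\vartheta)=\big(W-\tfrac32\tau,\ 1\big)\ \text{ on }B_{K_0},\qquad(\varphi,\vartheta)=\big(\tau\Psi(W/\tau),\ \Psi'(W/\tau)\big)\ \text{ outside }B_{K_0}.
\]
For large $k$, these functions are Lipschitz and supported in $B_{2r}$, and
\[
\nabla\varphi=\vartheta\nabla W,\qquad|\varphi|\le CU,\qquad|\vartheta W-\varphi|\le C\tau .
\]
The function $\pi=\A\nabla W\cdot\nabla\vartheta$ equals $\tau^{-1}\Psi''(W/\tau)\A\nabla W\cdot\nabla W$ outside $B_{K_0}$. It is supported in $\{cr\le|x|\le2r\}$ and satisfies $0\le\pi\le Cr^{-n}$ and $\int\pi\ge c$. Since $\langle LW,\vartheta\rho\rangle=0$,
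\[
\langle L\rho,\varphi\rangle=-\int\rho\,\pi+(q-1)\int U^{q-1}\psi\,(\vartheta W-\varphi)\,d\m .
\]
To estimate the last term, use $|\psi|\le\eta+C_\eta F(1,\psi)$ and apply \eqref{eq:tr} with $a=\beta$ to $\chi_{2R}\rho$. This gives
\[
\int_{B_{2r}}U^{q-1}|\psi|\,d\m\le C\eta+C_\eta(1+R^{\beta-1})\E_R=C\eta+o(1).
\]
As $\eta$ is arbitrary and $\tau\le c_04^{\ell\beta}R^{-\beta}$, the last term is $o(R^{-\beta})$. By \eqref{eq:lin}, \eqref{eq:contra} and \eqref{eq:small},
\begin{equation}\label{eq:up}
\limsup R^\beta\int\rho\,\pi\le C/\ell .
\end{equation}

\emph{Step 6:} We bound the same integral from below. For fixed $K>1$ let $a_K=(1-1/K)K^\beta\min_{\partial B_K}U$, so that $a_K\le c_0$ and $a_K\to c_0$ as $K\to\infty$. Consider the $p$-harmonic function
\[
h=a_K|x|^{-\beta}+\eta_*\Gamma(R^+).
\]
We have $h\le v$ on $\partial B_{R^+}$ by \eqref{eq:lift}, and $h\le v$ on $\partial B_K$ for large $k$ by \eqref{eq:low}. So $h\le v$ between these spheres, and in particular on the support of $\pi$. There, by \eqref{eq:uv},
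\[
\rho\ge(1-\eta)h-\Gamma-\omega_\eta .
\]
Moreover $\int\omega_\eta\pi\le C_\eta r^{1-n/p}\gamma^{1/p}=o(R^{-\beta})$ by \eqref{eq:contra}. Letting $k\to\infty$, and then $\eta\to0$ and $K\to\infty$, we obtain
\[
\liminf R^\beta\int\rho\,\pi\ge c\,\eta_*c_02^{-i_0\beta}>0 .
\]
The right side does not depend on $\ell$, so this contradicts \eqref{eq:up} for large $\ell$. Thus $R^{-\beta}\lesssim\gamma$ along a subsequence, and \eqref{eq:neck} follows from \eqref{eq:ann}.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:global}}

We remove the bubbles one at a time, starting with the most concentrated.

\begin{proposition}\label{prop:ind}
Consider a sequence of $(\gamma,M)$-critical functions $u$, with $M$ fixed and $\gamma\to0$. Suppose there are bubbles with $\|u-\sum_{i=1}^\nu\tilde U_i\|\to0$ and $Q(\tilde U_i,\tilde U_j)\to0$ for $i\ne j$. Then along a subsequence there are bubbles $U_i$ with $\|U_i-\tilde U_i\|\to0$ and
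\[
\Big\|u-\sum_{i=1}^\nu U_i\Big\|^p+\sum_{i<j}Q(U_i,U_j)+|J(u)-\nu J(U)|\lesssim\gamma .
\]
\end{proposition}

\begin{proof}
Moving bubbles by $o(1)$ in $\Wp$ changes each interaction by a bounded factor, so it suffices to estimate $Q(\tilde U_i,\tilde U_j)$. After relabeling and rescaling, we may assume that $\tilde U_1=U$ and that the other bubbles have scales at least $1$. Then $u\rightharpoonup U$. By section~\ref{ssec:lin}, after a further translation and dilation tending to the identity, we may assume that $u-U$ is normalized and that the other scales are at least $1/2$. We take $U_1=U$.

If $\nu=1$, the claim is Lemma~\ref{lem:one}. Let $\nu\ge2$, and assume the claim for $\nu-1$ bubbles and every $M$. Theorem~\ref{thm:neck} provides radii $R$ satisfying \eqref{eq:neck}. In particular,
\[
Q(U,\tilde U_j)\lesssim\bar R^{-\beta}\le R^{-\beta}\lesssim\gamma\qquad(j\geq2).
\]
Split $u=w+u'$, where $w=\chi_Ru$ and $u'=(1-\chi_R)u$. By \eqref{eq:others},
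\[
\|w-U\|\to0,\qquad\Big\|u'-\sum_{j\ge2}\tilde U_j\Big\|\to0 .
\]
By \eqref{eq:neck}, $J(u)=J(w)+J(u')+O(\gamma)$.

Both $w$ and $u'$ are $(C\gamma,M')$-critical for fixed $C$ and $M'$. If $\zeta$ is the cutoff for $u$ in \eqref{eq:crit}, take $\zeta\chi_{R/2}$ for $w$ and $\zeta(1-\chi_{2R})$ for $u'$. The first condition in \eqref{eq:crit} holds because $w=u$ where $\chi_{R/2}\ne0$, and $u'=u$ where $\chi_{2R}\ne1$. The second holds because
\[
N(w;E\cup B_{R/2}^c)+N(u';E\cup B_{4R})\lesssim N(u;E)+N(u;B_{4R}\setminus B_{R/2})\lesssim\gamma .
\]
Since $w-U$ is still normalized, Lemma~\ref{lem:one} gives $\|w-U\|^p+|J(w)-J(U)|\lesssim\gamma$. Applying the induction hypothesis to $u'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the theorem fails, there are functions $u_k$ satisfying its hypotheses with $\eta=1/k$ and $X_k>k\delta(u_k)$, where $X_k$ is the infimum of the left side of \eqref{eq:main} over all choices of $\nu$ bubbles. The sequence $X_k$ is bounded, so $\gamma_k:=X_k/k\to0$, and $\delta(u_k)\le\gamma_k$.

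The negative parts $u_k^-$ tend to zero in $L^q(\m)$. Testing $J'(u_k)$ with $u_k^-$ therefore gives $\|u_k^-\|^{p-1}\lesssim\gamma_k$. Since $J'(u_k)=J'(u_k^+)-J'(u_k^-)$ and $J(u_k)=J(u_k^+)+J(u_k^-)$, it follows that
\[
\delta(u_k^+)+\|u_k-u_k^+\|^p+|J(u_k)-J(u_k^+)|\lesssim\gamma_k .
\]
Proposition~\ref{prop:ind}, applied to $u_k^+$, gives $X_k\lesssim\gamma_k$ along a subsequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
Suppose that $u_k\ge0$, $\|u_k\|\le\Lambda$ and $d(u_k)^p>k\delta(u_k)$. Since $d(u_k)\le\Lambda$, we have $\delta(u_k)\to0$, and Struwe's theorem applies. If it gives $\nu\ge1$, we contradict Theorem~\ref{thm:main}. If it gives $\nu=0$, then $\|u_k\|\to0$, and testing with $u_k$ yields $\|u_k\|^{p-1}\lesssim\delta(u_k)$. So $d(u_k)^p\le\|u_k\|^p\lesssim\delta(u_k)$, again a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

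We construct a function that solves the equation exactly outside $\nu$ balls of fixed radius. Its blow-down is $p$-harmonic away from $\nu$ poles, while the blow-down of a sum of bubbles is not.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $z_i=iRe_n$, $U_i=U_{z_i,1}$ and $u^0=\max_iU_i$. Note that $u^0=U_i$ on $B_{R/2}(z_i)$. We will fix $K$ large, and then take $R\gg K$. For $u\ge0$, let $f[u]=U_i^{q-1}$ on each $B_K(z_i)$, and $f[u]=u^{q-1}$ elsewhere. Define
\[
u^{l+1}=\PP[f[u^l]],\qquad l\geq0 .
\]
Since $f[u^0]\ge U_i^{q-1}$ for each $i$, we have $u^1\ge u^0$. So the sequence $u^l$ is increasing.

\emph{Step 1:} We find a global upper bound. For $1\le\lambda\le K$, let
\[
f_i=(1+\lambda1_{B_K(z_i)^c})U_i^{q-1},\qquad\bar u=\PP\Big[\sum_if_i\Big].
\]
If $|x-z_i|\ge K$, then $\int_{B_t(x)}f_i\,d\m\le C\min\{1,(t/|x-z_i|)^{n-1}\}$ for all $t>0$, with $C$ independent of $\lambda$ and $K$. By \eqref{eq:wolff}, $\bar u\le C_1u^0$ outside $\bigcup_iB_K(z_i)$, where $C_1=C_1(n,p,\nu)\geq1$. Choose $\lambda=C_1^{q-1}$ and require $K\ge\lambda$. Then $f[\bar u]\le\sum_if_i$ and $u^0\le\bar u$. Hence $u^l\le\bar u$ for all $l$, and $u^l$ converges to a solution $u=u_R$ of $u=\PP[f[u]]$.

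\emph{Step 2:} We show that
\begin{equation}\label{eq:core}
U_i\le u\le U_i+CR^{-\beta}\quad\text{on }B_{R/2}(z_i).
\end{equation}
Translate so that $z_i=0$. Let $\tau=C_1\Gamma(R/2)$, so that $\bar u\le\tau$ on $\partial B_{R/2}$. Let $b=b_\alpha$ with $\alpha=\frac12\min\{1,\beta\}$, and consider $w_1=U+\tau(1+b)$ on the region $\{cK\le|x|\le R/2\}$, for a small fixed $c>0$.

On this region $\tau\le CU$, and $\tau|\nabla b|\le C|x|^{-\alpha}|\nabla U|$, with the analogous bound for second derivatives. So for $K$ large, expanding around $U$ and using \eqref{eq:bar} gives
\begin{align*}
-\Delta_pw_1&\ge-\Delta_pU+c'\tau|x|^{\beta-\alpha-n}&&\text{in }\Omega,\\
-A(\nabla w_1)\cdot e_1&\ge U^{q-1}+c'\tau|x|^{\beta-\alpha-n+1}&&\text{on }\partial\Omega .
\end{align*}
On the other hand, $w_1^{q-1}\le U^{q-1}+C\tau U^{q-2}$. Here $U^{q-2}\approx|x|^{\beta-n-p'}$ in the Sobolev case and $U^{q-2}\approx|x|^{\beta-n}$ in the trace case. Since $\alpha<1$, for $K$ large $w_1$ is a supersolution with source $w_1^{q-1}\m$ on this region.

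Now let $b_*=2\max_{|x|\ge K}b$ and $w=U+\tau(1+\min\{b,b_*\})$. For $c$ small, $w=U+\tau(1+b_*)$ on $B_{2cK}$, while $w=w_1$ on a neighborhood of $\{|x|\ge K\}$. A minimum of supersolutions is a supersolution, so $w$ is a supersolution with source $U^{q-1}\m$ on $B_K$. It follows that $w$ is a supersolution with source $f[w]\m$ on $B_{R/2}$. Also $w\ge u^0$ in $B_{R/2}$, and $w\ge\bar u$ on $\partial B_{R/2}$. By comparison and induction, $u^l\le w$ in $B_{R/2}$ for all $l$. This proves \eqref{eq:core}.

Since $J'(u)=\sum_i(U_i^{q-1}-u^{q-1})1_{B_K(z_i)}\m$, \eqref{eq:core} gives $\delta(u)\le CR^{-\beta}$. From \eqref{eq:core} and Step 1 we also get $\int u^q\,d\m\to\nu\int U^q\,d\m$. Hence $\|u\|^p\to\nu\|U\|^p$. Since $u(z_i+\cdot)\rightharpoonup U$ for each $i$, lower semicontinuity and uniform convexity give $\|u-\sum_iU_i\|\to0$.

\emph{Step 3:} Suppose that, along a sequence $R\to\infty$, there are sums of bubbles $\sigma$ with $\|u-\sigma\|^p=o(R^{-\beta})$. Then $\int\sigma^q\,d\m\to\nu\int U^q\,d\m$, so eventually $\sigma$ has at most $\nu$ summands. A weak limit of bubbles is either zero or a bubble, and $\sigma(z_i+\cdot)\rightharpoonup U$ for each $i$. So along a subsequence $\sigma$ has exactly one summand for each $i$, with scale $1+o(1)$ and center $z_i+o(1)$.

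Let $G=\sum_i\Gamma(\cdot-ie_n)$, and in the trace case reflect all functions evenly. Away from the poles $ie_n$, the gradient of $R^\beta\sigma(R\,\cdot)$ converges locally uniformly to $\nabla G$. Since $\|R^\beta\phi(R\,\cdot)\|^p=R^\beta\|\phi\|^p$, the gradient of $R^\beta u(R\,\cdot)$ converges to $\nabla G$ in $L^p_{\rm loc}$ away from the poles. There, the source term of $R^\beta u(R\,\cdot)$ has density $O(1/R)$ with respect to $\m$. Thus $G$ is $p$-harmonic away from the poles.

Let $\Phi\ne0$ be the flux of $A(\nabla\Gamma)$ through a sphere centered at the origin. The flux of $A(\nabla G)$ through a small sphere around each pole tends to $\Phi$. Its flux through large spheres tends to $\nu^{p-1}\Phi$. The divergence theorem gives $\nu^{p-1}=\nu$, which is impossible for $\nu\ge2$ and $p\ne2$. Therefore $d(u_R)^p\ge R^{-\beta}/C$.
\end{proof}

\end{document}
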